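\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\Sat}{\mathcal S}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Parrafo}[Thm]{\ }
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\numberwithin{equation}{section}

\title{Resolution of singularities and bi-Lipschitz equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a canonical principalization of complex analytic ideals by weighted blow ups, and prove that the whole process is a bi-Lipschitz invariant, in every dimension. Equivalent ideals need the same number of blow ups, have the same invariant at each step, and have corresponding centers and exceptional divisors. It follows that $C^1$ diffeomorphisms preserve this resolution of a hypersurface, and that Lipschitz equisingularity of an ideal implies simultaneous resolution.
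\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Constructive proofs of Hironaka's theorem \cite{Hir} choose their centers by means of numerical invariants. These are defined using derivatives and hypersurfaces of maximal contact, and it is not evident what they measure. Bravo, Encinas and Pascual-Escudero \cite{BEP} ask how much of the process of resolution is visible on arcs. They show that Hironaka's order, the invariant that follows the multiplicity at the first step, is computed by orders of contact along components of contact loci.

An order of contact is a rate of vanishing, so it only involves distances and absolute values. This suggests a stronger question. Forget the complex structure, and keep only the size of an ideal, as a function on a metric space and up to bounded factors. Does this determine a resolution? We show that it does, from the first blow up to the last.
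\bigskip

\noindent{\bf Bi-Lipschitz equivalence}
\medskip

For an ideal $I=\langle f_1,\ldots,f_r\rangle\subset\OO_{\CC^n,0}$ put $|I|=\max|f_i|$. We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. Following Bivi\`a-Ausina and Fukui \cite{BF}, a {\em bi-Lipschitz equivalence} from $I$ to $\tilde I$ is a germ of bi-Lipschitz homeomorphism $\phi$ of $(\CC^n,0)$ with
$$|\tilde I|\circ\phi\asymp|I|.$$
This includes bi-Lipschitz right and contact equivalence of functions. We do not assume that $\phi$ is subanalytic.

For plane curves, the work of Pham and Teissier \cite{PT} ties Lipschitz geometry to the Puiseux pairs, hence to the embedded resolution. Neumann and Pichon \cite{NP} study the corresponding problem for normal surfaces. In arbitrary dimension, the results we know of concern particular numbers. The multiplicity of a function is invariant \cite{RT}, and so are the order, the \L ojasiewicz exponent and the log canonical threshold of an ideal \cite{BF}. For zero sets see \cite{BFS}, \cite{Sam} and \cite{Bri}.
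\bigskip

\noindent{\bf Beyond the first blow up}
\medskip

A statement about the first center cannot simply be iterated, because $\phi$ does not lift to the blow up. Even $(x,y)\mapsto(x,\bar y)$ does not lift to the blow up of the origin. So we never lift $\phi$. Instead we record, on each model, the rates at which the various tangent directions are contracted by the map to $\CC^n$, and we differentiate along the most contracted directions first. The resulting centers can be recognized in $\CC^n$, from the volumes of connected sets on which the earlier data have prescribed size.

The algebraic part builds on the weighted centers of Abramovich, Temkin and W\l odarczyk \cite{ATW} and McQuillan \cite{McQ}, on their toroidal version due to Quek \cite{Quek}, and on the use of Rees algebras in \cite{EV} and \cite{Wlo}. Giving priority to a sheaf of vector fields is an idea taken from \cite{ABTW}. The normal form that we maintain for the differential is of the kind studied in \cite{HP} and \cite{BBGM}.
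\bigskip

\noindent{\bf Results}
\medskip

To each nonzero proper ideal $I$, Theorem \ref{principalization} attaches a canonical sequence of weighted blow ups of toroidal orbifolds
$$(\CC^n,0)=Y_0\longleftarrow Y_1\longleftarrow\cdots\longleftarrow Y_N,\qquad I\OO_{Y_N}=\OO(-D_1-\cdots-D_N).$$
The $k$-th center is selected by an invariant $w^{(k)}\in\QQ^n$, and $D_k$ is its exceptional divisor, suitably scaled. The size of an equation of $D_k$ is a function $\sigma_k$ on $\CC^n\setminus V(I)$, defined up to $\asymp$. Its rate of vanishing along an arc is the order of contact of the arc with the $k$-th center. Objects attached to $\tilde I$ carry a tilde. Our main result is the following.
\medskip

\noindent{\bf Theorem \ref{main}.} {\em Let $\phi$ be a bi-Lipschitz equivalence from $I$ to $\tilde I$. Then $N=\tilde N$, and $w^{(k)}=\tilde w^{(k)}$ and $\tilde\sigma_k\circ\phi\asymp\sigma_k$ for every $k$.}
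\medskip

The final models then have the same combinatorics.
\medskip

\noindent{\bf Theorem \ref{strata}.} {\em The map $\phi$ induces a bijection $F\mapsto\tilde F$ between the toroidal strata of $Y_N$ and those of $\tilde Y_N$, preserving dimensions and incidences. If $F$ is a divisor, the vectors $(\ord_FD_k)_k$ and $(\ord_{\tilde F}\tilde D_k)_k$ are proportional, and the ratio of the log discrepancy to the order of the ideal is the same for $F$ and $\tilde F$.}
\medskip

These are statements about ideals. For zero sets of arbitrary codimension not even the multiplicity is a bi-Lipschitz invariant \cite{BFSV}. For hypersurfaces we can say more.
\medskip

\noindent{\bf Theorem \ref{sets}.} {\em Let $\phi$ be a bi-Lipschitz homeomorphism of $(\CC^n,0)$ that maps a reduced hypersurface $V(f)$ onto a reduced hypersurface $V(\tilde f)$. If $\phi$ is of class $C^1$, or if $n\le3$, then Theorems \ref{main} and \ref{strata} hold for $\langle f\rangle$ and $\langle\tilde f\rangle$.}
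\medskip

For hypersurfaces, this extends the differential invariance of the multiplicity \cite{GL} to a full resolution. Finally, simultaneous resolution is one of the classical notions of equisingularity (see \cite{Lip}, \cite{Vil}). We show that it follows from the Lipschitz one.
\medskip

\noindent{\bf Theorem \ref{families}.} {\em Let $T\subsetneq(\CC^n,0)$ be smooth. Suppose that the germs of $I$ at the points of $T$ are bi-Lipschitz equivalent, by maps that preserve $T$. Then $I$ has a simultaneous log resolution over $T$.}
\bigskip

\noindent{\bf On the organization of the paper}
\medskip

Section \ref{sec:models} contains the basic definitions. The invariant and the center are constructed in Section \ref{sec:center}, and the principalization in Section \ref{sec:blowup}. Section \ref{sec:metric} describes the centers in metric terms. The theorems above are proved in Sections \ref{sec:main} and \ref{sec:appl}.

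\section{Scaled models and Rees algebras}\label{sec:models}

All spaces are complex analytic. They lie over an open neighborhood $\Omega$ of $0\in\CC^n$, which we shrink when necessary. The coordinates of $\CC^n$ are $u_1,\ldots,u_n$.
\bigskip

\noindent{\bf Toroidal orbifolds and scales}
\medskip

A {\em toroidal orbifold} is a separated analytic Deligne--Mumford stack $Y$ with a reduced divisor $E$, having \'etale charts which are open subsets of affine toric varieties, with $E$ as toric boundary. Local statements refer to such charts. Put $Y^\circ=Y\setminus E$. A {\em monomial} is a holomorphic function with no zeros in $Y^\circ$; locally it is a unit times a character. The sheaf $\Theta_Y$ of logarithmic vector fields has a local basis dual to $d\log\chi_1,\ldots,d\log\chi_n$, where the $\chi_a$ form a basis of characters. These fields preserve the ideal of any monomial.

We use two standard facts (see \cite{Quek}).
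\begin{enumerate}
\item[(T1)] If $x_1,\ldots,x_r$ vanish at $y$ and their differentials are independent on the fiber of $\Theta_Y$ at $y$, then $(Y,y)\cong\CC^r\times W$, with $W$ toroidal and the $x_i$ as coordinates on $\CC^r$.
\item[(T2)] An ideal of this germ which is stable under $\Theta_W$ and the $x_i\,\partial/\partial x_i$ is generated by products $x^\alpha\chi$, with $\chi$ a monomial of $W$.
\end{enumerate}
The first is the inverse function theorem. For the second, diagonalize the Euler fields modulo powers of the maximal ideal.

\begin{Def}
A {\em scaled model} is a proper morphism $\pi:Y\to\Omega$ from a toroidal orbifold, which identifies $Y^\circ$ with a dense open subset of $\Omega$, together with effective Cartier divisors $M_1\ge\cdots\ge M_n$ supported on $E$. Let $m_i$ be a local equation of $M_i$. We require that $\Theta_Y$ have local bases $\partial_1,\ldots,\partial_n$ for which the matrix $(\partial_iu_a/m_i)_{i,a}$ is holomorphic and invertible. Such a basis is a {\em frame}.
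\end{Def}

Thus $\partial_i$ has Euclidean length $\asymp|m_i|$, and $\partial_1$ is the shortest. The set $\Omega$ is a scaled model, with $E=\emptyset$ and $M_i=0$. The sheaf
$$\mathfrak g_j=\{\partial\in\Theta_Y:\ \partial u_a\in\langle m_j\rangle\text{ for all }a\}$$
is closed under brackets, because $m_j$ is a monomial. Each frame gives a basis of it:
$$\delta^j_i=\partial_i\quad(i\le j),\qquad \delta^j_i=\frac{m_j}{m_i}\,\partial_i\quad(i\ge j).$$
\medskip

\noindent{\bf Rees algebras}
\medskip

We allow rational weights. Finitely many pairs $(f,\lambda)$, with $f$ a function and $\lambda\in\QQ_{>0}$, generate a {\em Rees algebra} $\G=(\G^\mu)_{\mu\in\QQ}$. Here $\G^\mu$ is the ideal spanned by the products of generators of total weight at least $\mu$; in particular $\G^\mu=\OO$ for $\mu\le0$.

We call $\G$ {\em proper} at $y$ if its generators vanish at $y$, and denote the set of such points by $V(\G)$. Outside $V(\G)$, all the $\G^\mu$ are trivial. The {\em size} $|\G|=\max|f|^{1/\lambda}$ is locally well defined up to $\asymp$, and $|g|\lesssim|\G|^\mu$ for $g\in\G^\mu$. A partition of unity gives a continuous representative of the size on $Y$.

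A derivation $\delta$ {\em lowers $\G$ by $d$} if $\delta\G^\mu\subset\G^{\mu-d}$ for all $\mu$. It suffices to check this on generators.

\begin{Lemma}\label{matrix}
Let $v_1,\ldots,v_n\in\QQ$, and let $\delta_i'=\sum_kc_{ik}\delta_k$ be derivations, where $(c_{ik})$ is invertible and $c_{ik}\in\G^{v_k-v_i}$. Then the inverse matrix satisfies the same condition. Hence every $\delta_i$ lowers $\G$ by $v_i$ if and only if every $\delta_i'$ does.
\end{Lemma}

\begin{proof}
Each term of the minor obtained by deleting row $k$ and column $i$ lies in $\G^{v_k-v_i}$.
\end{proof}

\section{The invariant and the center}\label{sec:center}

Fix a scaled model $Y$. Tuples are ordered lexicographically.

\begin{Def}\label{type}
Let $w_1,\ldots,w_j\in\QQ_{\ge0}$. A Rees algebra $\G$ is {\em of type $(w_1,\ldots,w_j)$ at $y$} if it is proper at $y$ and there is a frame at $y$ such that:
\begin{enumerate}
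\item[(a)] for each $i\le j$ with $w_i>0$ there is $x_i\in\G^{w_i}$ such that $\partial_ix_i$ is a unit and $\partial_kx_i\in\langle x_i\rangle$ for $k>i$;
\item[(b)] $\delta^j_i$ lowers $\G$ by $w_{\min(i,j)}$, for $1\le i\le n$;
\item[(c)] $m_i/m_{i+1}\in\G^{w_{i+1}-w_i}$ for $i<j$.
\end{enumerate}
For $j=0$ we only require that $\G$ be proper, and any frame will do.
\end{Def}

By (c), $m_i/m_j\in\G^{w_j-w_i}$ for $i\le j$. Since $\delta_i^{j-1}=(m_{j-1}/m_j)\delta_i^j$ for $i\ge j$, such an algebra is also of type $(w_1,\ldots,w_{j-1})$.

\begin{Parrafo}\label{notation}
{\bf The inductive step.} Let $\G$ be of type $(w_1,\ldots,w_{j-1})$ at $y$, with a given frame, and let $v\in\QQ_{\ge0}$. Write
$$\delta_i=\delta^j_i,\qquad v_i=w_i\quad(i<j),\qquad v_i=v\quad(i\ge j).$$
Let $\Sat_v$ be the smallest Rees algebra that contains $\G$ and is lowered by $v$ by each of $\delta_j,\ldots,\delta_n$. It is generated by the pairs $(Lf,\lambda-rv)$ of positive weight, where $(f,\lambda)$ is a generator of $\G$ and $L$ is a product of $r\ge0$ of these derivations. Only finitely many weights occur, so finitely many pairs suffice.
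\end{Parrafo}

\begin{Lemma}\label{step}
With the notation of \ref{notation}:
\begin{enumerate}
\item[(i)] Every $\delta_i$ lowers $\Sat_v$ by $v_i$.
\item[(ii)] If $\HH\supset\G$ is of type $(w_1,\ldots,w_{j-1},v)$ for some frame, then every $\delta_i$ lowers $\HH$ by $v_i$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We begin with an observation. Let $\HH\supset\G$ be any Rees algebra and let $d\ge0$. Suppose that $\xi=\sum c_l\delta_l$ satisfies $\xi x_k\in\HH^{w_k-d}$ for all $k<j$ with $w_k>0$. Then
\begin{equation}\label{coef}
c_k\in\HH^{w_k-d}\qquad\text{for all }k<j.
\end{equation}
This is trivial if $w_k=0$. Otherwise consider $\xi x_k=\sum c_l\delta_lx_k$. The terms with $l>k$ lie in $\langle x_k\rangle$. By induction on $k$, those with $l<k$ lie in $\HH^{w_l-d}\G^{w_k-w_l}$. As $\delta_kx_k$ is a unit, (\ref{coef}) follows.

(i) Let $a<j\le b$, and write $[\delta_a,\delta_b]=\sum c_k\delta_k$. We have $\delta_a\delta_bx_k\in\G^{w_k-w_a}$ and $\delta_b\delta_ax_k\in\Sat_v^{w_k-w_a-v}$. So $c_k\in\Sat_v^{v_k-w_a-v}$, by (\ref{coef}) if $k<j$ and trivially if $k\ge j$. Now
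$$\delta_a\delta_bLf=\delta_b(\delta_aLf)+\sum_kc_k\,\delta_kLf.$$
Induction on the length $r$ of $L$ gives $\delta_aLf\in\Sat_v^{\lambda-rv-w_a}$, for all $a<j$ at once.

(ii) Let $\delta'_i=\sum c_{ik}\delta_k$ be the basis of $\mathfrak g_j$ given by the frame of $\HH$. By Lemma \ref{matrix} it suffices to show that $c_{ik}\in\HH^{v_k-v_i}$. For $k<j$ this is (\ref{coef}). For $i,k\ge j$ it is trivial. For $i<j\le k$ we have $\delta_i'\in\mathfrak g_i$, so $c_{ik}$ is divisible by $m_i/m_j\in\HH^{v-w_i}$.
\end{proof}

\begin{Def}\label{chain}
Fix a frame on an open set $U$. A {\em $j$-word of length $r$} is a product of $r$ operators of the form $\delta_i^j+h$, with $i\ge j$ and $h$ holomorphic. A {\em chain of weight $w\in\QQ^n_{\ge0}$} for an ideal $J$ on $U$ is a sequence of Rees algebras $\G_0\subset\cdots\subset\G_n$, with chosen generators, where $\G_0$ is generated by $J$ in weight one and, for $j\ge1$:
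\begin{enumerate}
\item[(1)] $\G_j$ is of type $(w_1,\ldots,w_j)$, for the given frame, wherever it is proper.
\item[(2)] The generators of $\G_j$ are pairs $(Lf,\lambda-rw_j)$, with $(f,\lambda)$ a generator of $\G_{j-1}$ and $L$ a $j$-word of length $r\ge0$, together with $(m_{j-1}/m_j,\,w_j-w_{j-1})$ if $j>1$ and $w_j>w_{j-1}$.
\item[(3)] If $w_j>0$, then $Lf$ is a unit for some such $(f,\lambda)$ and $L$ with $\lambda=rw_j$.
\end{enumerate}
\end{Def}

\begin{Lemma}\label{compare}
Given such a chain and $y\in U$, let $\HH\supset\G_0$ be of type $(w_1',\ldots,w_j')\le(w_1,\ldots,w_j)$ at $y$. Then equality holds, and $\HH\supset\G_j$ at $y$.
\end{Lemma}

\begin{proof}
By induction the first $j-1$ entries agree and $\HH\supset\G_{j-1}$. So $\G_{j-1}$ is proper at $y$, and Lemma \ref{step}(ii) shows that a $j$-word of length $r$ maps $\HH^\lambda$ into $\HH^{\lambda-rw_j'}$. Since $\HH$ is proper, (3) gives $w_j'\ge w_j$, hence equality. The inclusion follows from (2) and from condition (c) for $\HH$.
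\end{proof}

\begin{Prop}\label{exists}
Near any $y\in V(J)$ there is a chain for $J$ which is proper at $y$. It has the following properties, where $\Sat_v$ is formed from $\G_{j-1}$.
\begin{enumerate}
\item[(i)] $w_j$ is the least $v$ for which $\Sat_v$ is proper at $y$, and $|\G_j|\asymp|\Sat_{w_j}|$.
\item[(ii)] The generators of $\G_j$ have weights in $(0,1]\cap(\ZZ+\ZZ w_1+\cdots+\ZZ w_j)$.
\end{enumerate}
\end{Prop}

\begin{proof}
Suppose that $\G_{j-1}$ and a frame have been found, and use the notation of \ref{notation}. Consider the generators $(f,\lambda)$ and the products $L=\delta_{i_r}\cdots\delta_{i_1}$, with all indices at least $j$, such that $Lf(y)\ne0$. Necessarily $r\ge1$. Let $w_j$ be the largest value of $\lambda/r$, or $0$ if there is none. This is the least $v$ for which $\Sat_v$ is proper. By Lemma \ref{step}(i), $\Sat_{w_j}$ satisfies (b). If $w_j=0$, put $\G_j=\Sat_0$.

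Suppose that $w_j>0$, and let $f$ and $L$ attain the maximum. Put $x_j=\delta_{i_{r-1}}\cdots\delta_{i_1}f$, which has weight $w_j$ in $\Sat_{w_j}$. As $\delta_{i_r}x_j$ is a unit, so is $m_j/m_{i_r}$, and we may interchange $\partial_j$ and $\partial_{i_r}$. Next replace $\partial_k$ by $\partial_k-(\partial_kx_j/\partial_jx_j)\partial_j$ for $k>j$. Now (a) holds. These changes affect neither $\partial_1,\ldots,\partial_{j-1}$ nor the span of the $\partial_k/m_k$ with $k\ge j$. So they preserve everything arranged so far.

It remains to arrange (c). If $j=1$ or $w_j\le w_{j-1}$, put $\G_j=\Sat_{w_j}$. Otherwise let $q=m_{j-1}/m_j$ and $g_l=q^l\delta_{i_l}\cdots\delta_{i_1}f$. Then
$$g_{l+1}=q\,\delta_{i_{l+1}}g_l-l\,(\delta_{i_{l+1}}q)\,g_l,$$
and $q\delta_i=\delta_i^{j-1}$ lowers $\G_{j-1}$ by $w_{j-1}$ for $i\ge j$. Since $g_r$ is a unit times $q^r$, we get $q^r\in\G_{j-1}^{r(w_j-w_{j-1})}$. Define $\G_j$ by adjoining $(q,w_j-w_{j-1})$ to $\Sat_{w_j}$. This does not change the size, and (b) persists because $q$ is a monomial.

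Property (ii) is clear. The conditions of Definition \ref{chain} amount to finitely many relations at $y$, so they hold in a neighborhood.
\end{proof}

\begin{Parrafo}\label{global}
{\bf The center.} By Lemma \ref{compare}, the weight and the stalks at $y$ of this chain do not depend on any choice. Denote them by $w(y)$ and $\G_j(y)$. Smaller values of $w(y)$ correspond to worse points.

Let $y'\in V(J)$ be close to $y$. Lemma \ref{compare}, applied to the chain at $y$ and to $\HH=\G_j(y')$, gives
$$(w_1(y'),\ldots,w_j(y'))\ge(w_1(y),\ldots,w_j(y)).$$
In case of equality, $\G_j\subset\G_j(y')$, so $\G_j$ is proper at $y'$. Conversely, suppose that $\G_j$ is proper at $y'$. The same lemma, applied to the chain at $y'$ and to $\HH=\G_j$, gives equality and $\G_j\supset\G_j(y')$.

Assume that $V(J)$ meets the compact fiber $\pi^{-1}(0)$, and let $w$ be the minimum of $w(y)$ there. After shrinking $\Omega$, it is the minimum on all of $V(J)$. By what we just saw, there are Rees algebras $\G_0\subset\cdots\subset\G_n$ on $Y$ such that $\G_j$ has stalk $\G_j(y)$ where $w(y)$ begins with $w_1,\ldots,w_j$, and is trivial elsewhere. We call $w$ the {\em invariant} and $\G_n$ the {\em center} of $J$.
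\end{Parrafo}

\section{Principalization}\label{sec:blowup}

Let $J\ne0$ have invariant $w$ and center $\G=\G_n$. Put $S=\{i:w_i>0\}$, and let $\ell$ be the least common denominator of the $w_i$.

\begin{Parrafo}\label{shape}
{\bf The local form of the center.} Let $y\in V(\G)$. The matrix $(\partial_kx_i(y))_{k,i\in S}$ is triangular and invertible, so $(Y,y)\cong\CC^S\times W$ by (T1). Let $\xi_i=\partial/\partial x_i$ for $i\in S$, and let the $\xi_i$ with $i\notin S$ be a basis of $\Theta_W$. Then
\begin{equation}\label{change}
\partial_k=\sum_ic_{ki}\,\xi_i,\qquad c_{ki}\in\G^{w_i-w_k},
\end{equation}
because $c_{ki}=\partial_kx_i$ for $i\in S$. By Lemma \ref{matrix}, $\xi_i$ lowers $\G$ by $w_i$. Hence (T2) applies to each $\G^\mu$. If $x^\alpha\chi\in\G^\mu$, differentiation gives $\chi\in\G^{\mu-\alpha\cdot w}$. So $\G$ is generated by the $(x_i,w_i)$ and by monomials $(\chi,\lambda)$ of $W$, with $\ell\lambda\in\ZZ$.
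\end{Parrafo}

\begin{Parrafo}\label{blowup}
{\bf The blow up} (cf. \cite{Quek}, \cite{Wlo}). Let $B\to Y$ be the spectrum of the normalization of $\bigoplus_{k\in\ZZ}\G^{k/\ell}s^{-k}$. Let $B_+$ be the open set where $fs^{-\ell\lambda}\ne0$ for some generator $(f,\lambda)$. The weighted blow up of $\G$ is $Y'=[B_+/\CC^*]$. It is proper over $Y$, and is an isomorphism outside $V(\G)$. Put $t=s^\ell$ and $D=\{t=0\}$.

By \ref{shape}, locally $B=\CC^S\times W'$, with coordinates $x_i'=t^{-w_i}x_i$ on the first factor. Here $W'\to W\times\CC_s$ is the birational toric morphism obtained by adjoining the $t^{-\lambda}\chi$ and normalizing. The charts of $Y'$ are slices to the action. So $Y'$ is toroidal, and its boundary is the union of $D$ and the preimage of $E$.

A basis of $\Theta_B$ consists of the $\partial/\partial x_i'$, a basis of $\Theta_W$, and the generator of the action. Therefore the $t^{w_i}\xi_i$ form a basis of $\Theta_{Y'}$.
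\end{Parrafo}

\begin{Prop}\label{improve}
With $M_i'=M_i+w_iD$, the orbifold $Y'$ is a scaled model. The ideal $J'=t^{-1}J\OO_{Y'}$ satisfies $w(y')>w$ at every $y'\in V(J')$.
\end{Prop}

\begin{proof}
Nothing changes outside $V(\G)$, so we work over a neighborhood of a point of $V(\G)$, with the chain of Proposition \ref{exists}. By (\ref{change}), the matrix $(t^{w_k-w_i}c_{ki})$ is holomorphic, and its determinant is the unit $\det(c_{ki})$. So the $\partial_i'=t^{w_i}\partial_i$ form a basis of $\Theta_{Y'}$, and $\partial_i'/m_i'=\partial_i/m_i$. Condition (c) shows that $m'_i/m'_{i+1}$ is holomorphic. This proves the first claim.

Let $\G'_j$ be generated by the $(t^{-\lambda}f,\lambda)$, for the generators $(f,\lambda)$ of $\G_j$. We check that this is a chain of weight $w$ for $J'$. If $\delta=\delta_i^j$ and $d=w_{\min(i,j)}$, the corresponding field on $Y'$ is $\delta'=t^d\delta$. For $h$ holomorphic and $\ell\mu\in\ZZ$,
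$$t^{d-\mu}\circ(\delta+h)\circ t^{\mu}=\delta'+h',\qquad\text{where }h'=t^dh+\mu\,\delta't/t\text{ is holomorphic}.$$
This identity carries conditions (2), (3) and (b) over to $Y'$. Condition (c) is clear. Condition (a) holds wherever $\G_j'$ is proper, because $\partial'_kx'_i\equiv t^{w_k-w_i}\partial_kx_i$ modulo $x_i'$.

If $w(y')\le w$, Lemma \ref{compare} gives $\G_n'\subset\G_n(y')$, so $\G_n'$ is proper at $y'$. This contradicts the definition of $B_+$.
\end{proof}

Start with $Y_0=\Omega$ and $I_0=I$. As long as $V(I_{k-1})$ meets the fiber over $0$, let $w^{(k)}$ be the invariant of $I_{k-1}$ and let $\sigma_k$ be the size of its center. Let $Y_k$, $D_k$, $t_k$ and $I_k$ be the objects denoted above by $Y'$, $D$, $t$ and $J'$. In the charts of $Y_k$ we have $\sigma_k\asymp|t_k|$.

\begin{Thm}\label{principalization}
For every nonzero proper ideal $I\subset\OO_{\CC^n,0}$, this process stops after a finite number $N$ of steps, and $I\OO_{Y_N}=\OO(-D_1-\cdots-D_N)$. On each $Y_k$:
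\begin{enumerate}
\item[(i)] the boundary is the support of $D_1+\cdots+D_k$, and $M_i=\sum_{h\le k}w_i^{(h)}D_h$;
\item[(ii)] locally, every monomial has a positive power which is a unit times a Laurent monomial in $t_1,\ldots,t_k$.
\end{enumerate}
\end{Thm}

\begin{proof}
The $w^{(k)}$ increase strictly. Suppose that the sequence is infinite and that its first $j-1$ entries are eventually constant. By Proposition \ref{exists}(ii) and condition (3), the $j$-th entries eventually have the form $0$ or $\lambda/r$, with $\lambda$ in a finite set and $r$ a positive integer. They are eventually nondecreasing, hence eventually constant. For $j=n$ this is a contradiction. The other assertions follow from \ref{blowup} and Proposition \ref{improve}.
\end{proof}

\begin{Rem}
On $Y_0$, condition (c) says that $w_1\ge\cdots\ge w_n$. By Lemma \ref{compare}, the first center is therefore the maximal admissible center of \cite{ATW}. If $I$ defines a hypersurface $X$ of multiplicity $m$, then $w^{(1)}_1=1/m$, and $w^{(1)}_1/w^{(1)}_2$ is Hironaka's order $\ord_X^{(n-1)}(0)$. The order of $\G_1$ along an arc of $X$ is $m$ times the $\QQ$-persistance studied in \cite{BEP}.
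\end{Rem}

\begin{Ex}
Let $I=\langle x,y\rangle\cdot\langle x^2-y^2z\rangle$. Then $w^{(1)}=(\frac13,\frac13,0)$, and $Y_1$ is the blow up of the $z$-axis. In the chart $x=sx'$, $y=s$, we have $I_1=\langle x'^2-z\rangle$ and $(m_1,m_2,m_3)=(s,s,1)$. A frame is $\partial_{x'},\,s\partial_s,\,\partial_z$. The total transform already has normal crossings, but $V(I_1)$ is tangent to the short directions at the origin. The algorithm detects this: $w^{(2)}=(\frac12,0,1)$, with center generated by $(x',\frac12)$, $(z,1)$ and $(s,1)$.
\end{Ex}

\section{A metric description of the centers}\label{sec:metric}

\begin{Parrafo}\label{setting}
{\bf The setting.} Fix $k<N$ and put $Y=Y_k$. Let $w=w^{(k+1)}$ and $\G_0,\ldots,\G_n$ be attached to $I_k$ as in \ref{global}. We regard
$$a_j=|\G_j|\qquad\text{and}\qquad\mu_i=\prod_{h\le k}\sigma_h^{w_i^{(h)}}\asymp|m_i|$$
as functions on $Y^\circ\subset\Omega$. Fix $j\ge1$ and a rational number $v$ with $0\le v\le w_j$, and define $v_i$ as in \ref{notation}. Put $b=a_j$ if $v=w_j$, and $b=1$ if $v<w_j$.

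For $p\in Y^\circ$, $0<\rho<1$ and $C\ge1$, let $R(p,\rho,C)$ be the set of $z\in Y^\circ$ such that
$$|z-p|\le C\mu_j(p)\rho^v,\qquad a_{j-1}(z)\le C\rho,\qquad \frac1C\le\frac{\sigma_h(z)}{\sigma_h(p)}\le C\quad(h\le k).$$
We will compare Euclidean volumes with
$$\vartheta(p,\rho)=\prod_{i=1}^n\bigl(\mu_{\min(i,j)}(p)\,\rho^{v_i}\bigr)^2.$$
Apart from $v$, both $R$ and $\vartheta$ involve only data that come before $w_j$ and $\G_j$ in the algorithm.
\end{Parrafo}

\begin{Prop}\label{metric}
Let $\Omega$ be small enough. In each statement below the constants do not depend on $p$ or $\rho$, and the conclusion holds for all sufficiently small $|p|$ and $\rho$.
\begin{enumerate}
\item[(i)] Let $v=w_j$. There is $C$ such that, if $a_j(p)\le\rho$, then $p$ lies in a compact connected subset of $R(p,\rho,C)$ of volume at least $\vartheta(p,\rho)/C$.
\item[(ii)] Given $C$ and $\varepsilon>0$, there is $K$ such that the part of $R(p,\rho,C)$ where $b\ge K\rho$ has volume at most $\varepsilon\,\vartheta(p,\rho)$.
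\item[(iii)] Let $v=w_j$. Given $C$ and $K$, there is $K'$ with the following property. If $a_j\le K\rho$ at one point of a connected subset of $R(p,\rho,C)$, then $a_j\le K'\rho$ on all of that subset.
\end{enumerate}
\end{Prop}

The proof uses two facts about families of sets definable in the o-minimal structure $\mathbb R_{\rm an}$. The members of such a family have a bounded number of connected components. Moreover, two points of one component can be joined in it by a continuous, piecewise $C^1$ path belonging to a fixed definable family. These follow from cell decomposition, triangulation and definable triviality \cite[Chapters 3, 8 and 9]{vdD}. We also need two local estimates.

\begin{Parrafo}\label{list}
{\bf A differential inequality.} Let $y\in\pi^{-1}(0)\cap V(\G_{j-1})$. Take the chain at $y$, and write $\delta_i=\delta_i^j$. Consider the pairs
$$(\delta_{i_r}\cdots\delta_{i_1}f,\ \lambda-v_{i_1}-\cdots-v_{i_r})$$
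of positive weight, where $(f,\lambda)$ is a generator of $\G_{j-1}$ and the indices are now arbitrary. We call $r$ the {\em length} of the pair. By Lemma \ref{step}(i) these pairs generate $\Sat_v$.

Only finitely many weights occur. So there is $r_0$ such that every pair is an $\OO_{Y,y}$-linear combination of pairs of the same weight and of length at most $r_0$. Let $\mathcal L$ be the finite set of pairs of length at most $r_0$. By Proposition \ref{exists}(i), near $y$ we have
\begin{equation}\label{size}
b\asymp\max_{(g,\lambda)\in\mathcal L}|g|^{1/\lambda};
\end{equation}
if $v<w_j(y)$, both sides are bounded away from zero. Put
$$e_i=\rho^{v_i}\delta_i,\qquad \Bigl\|\sum c_ie_i\Bigr\|=\max|c_i|,\qquad \beta=1+\sum_{(g,\lambda)\in\mathcal L}|\rho^{-\lambda}g|^2.$$
Each $e_i(\rho^{-\lambda}g)$ is a linear combination of $1$ and of the functions $\rho^{-\lambda'}g'$ with $(g',\lambda')\in\mathcal L$. The coefficients are bounded independently of $\rho$. Hence, for tangent vectors $\xi$ at points of $Y^\circ$ near $y$,
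\begin{equation}\label{gronwall}
|d\log\beta(\xi)|\lesssim\|\xi\|.
\end{equation}
By (\ref{size}), a bound on $\beta$ gives a bound on $b/\rho$, and conversely.

Choose a semianalytic open neighborhood $U$ of $y$, relatively compact in a chart, and so small that the relations at $y$ that we use hold near $\overline U$. Finitely many such $U$ cover $\pi^{-1}(0)\cap V(\G_{j-1})$. For $\Omega$ and $C\rho$ small, their images cover $R(p,\rho,C)$.
\end{Parrafo}

\begin{Parrafo}\label{functions}
{\bf Normalized functions.} Fix $C$, and suppose that some $z_0\in\overline U$ lies over $R=R(p,\rho,C)$. Let $\mathcal F$ be the finite family of functions
$$\frac{u_a-u_a(p)}{\mu_j(p)\rho^v},\qquad\frac{\chi_a}{\chi_a(z_0)}\quad(1\le a\le n),\qquad\frac{x_i}{\rho^{w_i}}\quad(i<j,\ w_i>0).$$
Let $R_U\subset\overline U\setminus E$ be defined by the inequalities
$$|G|\le C_1\quad(G\in\mathcal F),\qquad|\chi_a/\chi_a(z_0)|\ge1/C_1,\qquad|f|\le C_1\rho^\lambda,$$
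where $(f,\lambda)$ runs over the generators of $\G_{j-1}$. By Theorem \ref{principalization}(ii) we can choose $C_1$, depending only on $C$, so that $R_U$ contains every point of $\overline U$ over $R$. The sets $R_U$ are compact and belong to one definable family. On them, $|m_i|\asymp\mu_i(p)$. We claim that at points of $R_U$,
\begin{equation}\label{norm}
\|\xi\|\lesssim\max_{G\in\mathcal F}|dG(\xi)|.
\end{equation}

Suppose that the right side is at most $1$, and write $\xi=\sum c_ie_i=\sum\gamma_i\partial_i$. The functions $u_a$ give $|\gamma_im_i|\lesssim|m_j|\rho^v$, which bounds $c_i$ for $i\ge j$. The functions $\chi_a$ bound every $\gamma_i$. It remains to show that $|\gamma_i|\lesssim\rho^{w_i}$ when $i<j$ and $w_i>0$. We know that $|\sum_l\gamma_l\partial_lx_i|\lesssim\rho^{w_i}$. By (a) and (b), $|\partial_lx_i|\lesssim\rho^{w_i}$ for $l>i$, and $|\partial_lx_i|\lesssim\rho^{w_i-w_l}$ for $l<i$. As $\partial_ix_i$ is a unit, induction on $i$ proves the claim.
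\end{Parrafo}

\begin{proof}[Proof of Proposition \ref{metric}]
(i) Lift $p$ to a point $z$ of some $U$. Since $a_j(p)$ is small, $U$ is centered at a point of $V(\G_j)$. The functions $\log(\chi_a/\chi_a(z))$ are coordinates on a polydisc around $z$ whose radius does not depend on $z$. In these coordinates the $\partial_i$ have uniformly bounded holomorphic coefficients, and their determinant is uniformly bounded away from zero. By Cauchy's estimates there is $c>0$, independent of $z$, such that
$$\tau\longmapsto\exp\Bigl(\sum\tau_i\partial_i\Bigr)z$$
is defined and injective for $|\tau_i|\le c$, with Jacobian $\asymp1$. Let $\Pi\subset\CC^n$ be the image of the polydisc
$$|\tau_i|\le c\,\rho^{v_i}\,|m_{\min(i,j)}(z)/m_i(z)|.$$
It lies in $\Omega$ if $c$ and $|p|$ are small. Each monomial varies by a bounded factor on it. In our coordinates $\pi$ has real Jacobian $\asymp\prod|m_i|^2$, and its fibers have bounded cardinality. So $\vol\Pi\gtrsim\vartheta(p,\rho)$.

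Along the trajectories, the Euclidean speed is $\lesssim\max_{i\le j}|m_i(z)|\rho^{w_i}$. This is $\lesssim\mu_j(p)\rho^{w_j}$, because $m_i/m_j\in\G_j^{w_j-w_i}$ and $a_j(p)\le\rho$. The speed in the norm $\|\cdot\|$ is bounded, so $\beta$ stays bounded by (\ref{gronwall}). Hence $a_{j-1}\lesssim a_j\lesssim\rho$ on $\Pi$, and $\Pi\subset R(p,\rho,C)$ for a suitable $C$.

(ii) Let $\eta>1$, and let $z\in U$ lie over a point of $R$ where $b\ge K\rho$. Call a pair $(g,\lambda)\in\mathcal L$ of length $r$ {\em small} if $|g(z)|\le C_1\eta^r\rho^\lambda$. The pairs of length zero are small. If $K$ is large in terms of $\eta$, then (\ref{size}) shows that some pair is not small. A shortest such pair has the form $(\delta_ig,\lambda-v_i)$, where $(g,\lambda)$ is small, say of length $r$. The function $G_0=g/(C_1\eta^r\rho^\lambda)$ satisfies
$$|G_0(z)|\le1,\qquad|e_iG_0(z)|>\eta.$$

Consider the matrix $(e_lG(z))$, with $G\in\mathcal F\cup\{G_0\}$ and $1\le l\le n$. By (\ref{norm}) its $n$ singular values are $\gtrsim1$, and the largest exceeds $\eta$. By the Cauchy--Binet formula, some maximal minor has modulus $\gtrsim\eta$. On the other hand, $|\det(e_lu_a)|^2\asymp\vartheta(p,\rho)$.

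So the points $z$ under consideration fall into a bounded number of measurable sets with the following property. On each of them, $n$ of our functions define a map into a fixed polydisc, whose real Jacobian with respect to the Euclidean volume is $\gtrsim\eta^2/\vartheta(p,\rho)$. These maps belong to one definable family, so their fibers have a bounded number of isolated points. By the change of variables formula, the total volume is $\lesssim\vartheta(p,\rho)/\eta^2$. The implied constant does not depend on $\eta$, so it suffices to take $\eta$ large.

(iii) Join two points of a connected component of $R_U$ by a path in a fixed definable family. Along the path, the real and imaginary parts of each $G\in\mathcal F$ are bounded, and have a bounded number of intervals of monotonicity. So their total variation is bounded. By (\ref{norm}) and (\ref{gronwall}), $\beta$ varies by a bounded factor on the component. Thus a bound for $a_j/\rho$ at one of its points gives a uniform bound at all of them.

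The images of the components of the various $R_U$ are compact, are bounded in number, and cover the given connected set. Any two points of that set are therefore linked by a sequence of such images, of bounded length, each meeting the next. Apply the previous paragraph along this sequence.
\end{proof}

\section{Invariance of the resolution}\label{sec:main}

\begin{Thm}\label{main}
Let $\phi$ be a bi-Lipschitz equivalence between nonzero proper ideals $I$ and $\tilde I$ of $\OO_{\CC^n,0}$. Then $N=\tilde N$. For every $k$, $w^{(k)}=\tilde w^{(k)}$, and $\tilde\sigma_k\circ\phi\asymp\sigma_k$ on $Y_{k-1}^\circ$.
\end{Thm}

\begin{proof}
Suppose that the first $k\ge0$ steps agree in this sense. Since $Y_h^\circ$ is the part of $Y_{h-1}^\circ$ where $\sigma_h\ne0$, the map $\phi$ carries $Y_k^\circ$ onto $\tilde Y_k^\circ$. As $|I_k|\asymp|I|/(\sigma_1\cdots\sigma_k)$, we have $|\tilde I_k|\circ\phi\asymp|I_k|$. The process stops exactly when this function is bounded away from zero near the origin. So $k=N$ if and only if $k=\tilde N$.

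Assume that it does not stop, and use the notation of \ref{setting} on both sides. We have $\tilde\mu_i\circ\phi\asymp\mu_i$ and $\tilde a_0\circ\phi\asymp a_0$. We prove by induction on $j\ge1$ that
$$w_j=\tilde w_j\qquad\text{and}\qquad\tilde a_j\circ\phi\asymp a_j.$$
Since $\sigma_{k+1}=a_n$, this will complete the proof.

By symmetry assume $w_j\le\tilde w_j$, and take $v=w_j$ on both sides. Let $|p|$ and $\rho$ be small, with $a_j(p)\le\rho$, and let $\Pi$ be the set given by Proposition \ref{metric}(i). The map $\phi$ changes distances and volumes by bounded factors. By the inductive hypotheses there is $C'$, independent of $p$ and $\rho$, such that
$$\phi(\Pi)\subset\tilde R(\phi(p),\rho,C'),\qquad\vol\phi(\Pi)\ge\tilde\vartheta(\phi(p),\rho)/C'.$$
By Proposition \ref{metric}(ii), applied to $\tilde I$ with $\varepsilon<1/C'$, the set $\phi(\Pi)$ contains a point where $\tilde b<K\rho$.

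Now $V(\G_j)$ meets $\pi^{-1}(0)$ and $Y^\circ$ is dense, so such points $p$ exist for arbitrarily small $\rho$. Hence $\tilde b$ is not the constant $1$. This means that $\tilde w_j=w_j$ and $\tilde b=\tilde a_j$.

Since $\phi(\Pi)$ is connected, Proposition \ref{metric}(iii) gives $\tilde a_j(\phi(p))\le K'\rho$. This holds for all small $\rho\ge a_j(p)$, and $\tilde a_j$ is bounded. Therefore $\tilde a_j\circ\phi\lesssim a_j$. As $w_j=\tilde w_j$, the same argument applies to $\phi^{-1}$ and gives the reverse inequality.
\end{proof}

\begin{Thm}\label{strata}
Under the same hypotheses, there is a bijection $F\mapsto\tilde F$ between the toroidal strata of $Y_N$ over $\Omega$ and those of $\tilde Y_N$ over $\phi(\Omega)$. It preserves dimensions and incidences, and $\tilde\pi(\tilde F)=\phi(\pi(F))$. If $F$ has codimension one, the vectors $(\ord_FD_k)_k$ and $(\ord_{\tilde F}\tilde D_k)_k$ are proportional, and
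$$\frac{A(F)}{\ord_FI}=\frac{A(\tilde F)}{\ord_{\tilde F}\tilde I},$$
where $A$ denotes the log discrepancy over $\CC^n$.
\end{Thm}

\begin{proof}
We work with the underlying topological spaces. Let $\Gamma_k\subset Y_k\times\tilde Y_k$ be the closure of the graph of $\phi$ over $\Omega\setminus V(I)$. Its projections are proper and surjective. By normality, each $y\in Y_k$ has a basis of neighborhoods that remain connected when the preimage of $V(I)$ is removed. So the fiber of $\Gamma_k$ over $y$ is a decreasing intersection of compact connected sets, and is connected. The same holds for the other projection.

Write $\sigma^e=\prod\sigma_h^{e_h}$. For $y\in Y_k$ put
\begin{align*}
P(y)&=\{e\in\QQ^k:\ \sigma^e\text{ is bounded near }y\},\\
Q(y)&=\{e\in\QQ^{k+1}:\ \sigma^e\text{ is bounded near }y\}\qquad(k<N).
\end{align*}
By Theorem \ref{principalization}(ii), the strata of $Y_k$ are the connected components of the level sets of $P$. The stratum of $y$ has codimension $k-\dim(P(y)\cap-P(y))$. We need two properties of $Q$.

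First, $Q$ is locally constant on the part of a stratum where $\sigma_{k+1}=0$. Indeed, by \ref{shape} all the $\sigma_h$ are, up to $\asymp$, invariant under translation along that part. Where $\sigma_{k+1}\ne0$, we have $Q=P\times\QQ$.

Second, if $y'\in Y_{k+1}$ lies over $y$ and $z_\nu\to y'$ is any sequence in $\Omega\setminus V(I)$, then
\begin{equation}\label{cone}
P(y')=\{e'-e'':\ e',e''\in Q(y),\ \sigma^{e''}(z_\nu)\not\to0\}.
\end{equation}
To see this, use the notation of \ref{blowup}. A character which is regular at a point of $W'$ is a quotient of two characters regular on all of $W'$, the second of which does not vanish at that point. By Theorem \ref{principalization}(ii), each of these two has size $\sigma^e$ for some $e\in Q(y)$. The other inclusion is clear.

We now prove by induction on $k$ that $P(y)=\tilde P(\tilde y)$ for $(y,\tilde y)\in\Gamma_k$. This is trivial for $k=0$. Assume it for $k$, and let $Z\subset\tilde Y_k$ be the fiber of $\Gamma_k$ over $y$. It lies in one stratum. By Theorem \ref{main}, $\tilde\sigma_{k+1}$ vanishes either everywhere or nowhere on $Z$. Hence $\tilde Q$ is constant on $Z$. If $e\in\tilde Q(\tilde y)$, then $\tilde\sigma^e$ is bounded near the compact set $Z$, so $\sigma^e$ is bounded near $y$. By symmetry, $Q(y)=\tilde Q(\tilde y)$. Theorem \ref{main} and (\ref{cone}) give the assertion for $k+1$.

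A proper surjection with connected fibers induces a bijection on connected components, and this remains true over any subset. Applying this to the level sets of $P$ and $\tilde P$ gives the bijection of strata. It preserves dimensions and satisfies $\tilde\pi(\tilde F)=\phi(\pi(F))$. It preserves incidences because the projections of $\Gamma_N$ are proper.

On a divisorial stratum $F$, the set $P$ is the half-space $\sum e_k\ord_FD_k\ge0$. This gives the proportionality. Finally, $\ord_FI=\sum_k\ord_FD_k$, and
$$A(F)=\sum_i\ord_FM_i=\sum_{i,k}w_i^{(k)}\ord_FD_k.\qedhere$$
\end{proof}

\section{Hypersurfaces and families}\label{sec:appl}

\begin{Thm}\label{sets}
Let $f,\tilde f\in\OO_{\CC^n,0}$ define reduced hypersurfaces, and let $\phi$ be a bi-Lipschitz homeomorphism of $(\CC^n,0)$ with $\phi(V(f))=V(\tilde f)$. If $\phi$ is of class $C^1$, or if $n\le3$, then $|\tilde f|\circ\phi\asymp|f|$. Hence Theorems \ref{main} and \ref{strata} apply.
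\end{Thm}

\begin{proof}
Homeomorphisms preserve irreducible components \cite{GL}, so we may assume that $f$ and $\tilde f$ are irreducible. The local first homology of each complement is then $\ZZ$. So $f$ and $\tilde f\circ\phi$ have the same winding numbers along small loops, up to sign.

Let $m=\ord_0f$. For $\varrho\le0$ put
$$h(x,\varrho)=\log\max_{0\le i\le m}\|D^if(x)\|e^{i\varrho},$$
and define $\tilde h$ likewise. In the variable $\varrho$, the function $h$ is convex and piecewise linear, with slopes in $\{0,\ldots,m\}$. For $x$ near $0$ it is bounded at $\varrho=0$, and it tends to $\log|f(x)|$ as $\varrho\to-\infty$.

Suppose that the conclusion fails. Then there are points $x_\nu\to0$, and intervals of length tending to infinity, on which $h(x_\nu,\cdot)$ and $\tilde h(\phi(x_\nu),\cdot)$ have constant slopes $d\ne\tilde d$. Let $\log r_\nu$ be the midpoint of the interval. Rescale by $1/r_\nu$ around $x_\nu$ and $\phi(x_\nu)$, and pass to a subsequence. Suitable multiples of $f$ and $\tilde f$ converge to nonzero homogeneous polynomials $g$ and $\tilde g$, of degrees $d$ and $\tilde d$. The rescaled maps converge to a bi-Lipschitz homeomorphism $\psi$ of $(\CC^n,0)$, which is real linear if $\phi$ is $C^1$.

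By Hurwitz's theorem, $\psi(V(g))=V(\tilde g)$. Winding numbers pass to the limit, so corresponding irreducible factors of $g$ and $\tilde g$ have the same exponent. They also have the same degree. Indeed, the multiplicity of a complex germ is preserved by ambient $C^1$ diffeomorphisms \cite{GL}, and that of a germ of dimension at most two by bi-Lipschitz homeomorphisms \cite{BFS}. So $d=\tilde d$, a contradiction.
\end{proof}

\begin{Rem}
The proof works for all bi-Lipschitz $\phi$ in any dimension in which such maps preserve the multiplicity of hypersurfaces. See \cite{Sam} for dimension four.
\end{Rem}

\begin{Thm}\label{families}
Let $I\ne0$ be an ideal, let $T\subsetneq(\CC^n,0)$ be a smooth germ with ideal $I_T$, and let $r:(\CC^n,0)\to T$ be a holomorphic retraction. Suppose that for each $\tau\in T$ near $0$, the germs of $I$ at $0$ and at $\tau$ are bi-Lipschitz equivalent by a map that preserves $T$. Then there is a log resolution $Z\to\Omega$ of $I\cdot I_T$ such that the manifold $Z$, and all intersections of components of its normal crossing divisor, are smooth over $T$.
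\end{Thm}

No uniformity in $\tau$ is assumed. The hypothesis holds for the total space of any bi-Lipschitz trivial family of germs of functions or ideals.

\begin{proof}
Put $d=\dim T$ and $J=I\cdot I_T$. Since $|I_T|$ is comparable to the distance to $T$, the germs of $J$ along $T$ are bi-Lipschitz equivalent. Let $\pi:Y\to\Omega$ be the principalization of $J$ at $0$. By \ref{global}, the sequence for the germ at $\tau$ is obtained by omitting the steps whose centers miss the fiber over $\tau$.

The rank of $d\pi$ on the fiber of $\Theta_Y$ at $y$ is the number of indices $i$ with $m_i(y)\ne0$. Its minimum on $\pi^{-1}(\tau)$ is the number of $M_i$ that miss this fiber. By Theorems \ref{principalization}(i) and \ref{main}, this number does not depend on $\tau\in T$.

The ideal $I_T\OO_Y$ is a factor of the invertible ideal $J\OO_Y$, so it is locally generated by a monomial. Hence $\pi^{-1}(T)$ is a union of strata. By Sard's theorem, a general $\tau$ is a regular value of the maps from these strata to $T$. The rank is thus at least $d$ over $\tau$, and therefore over $0$.

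As $\Theta_Y$ preserves $I_T\OO_Y$, the image of $d\pi$ at a point over $0$ is contained in the tangent space of $T$. So it equals that space. The coordinate fields of $T$ therefore lift locally, along $r\circ\pi$, to logarithmic vector fields. By averaging we make the lifts invariant under the finite stabilizer. Their flows show that the coarse space of $Y$, with its boundary, is locally a product over $T$. On this coarse space $J$ is invertible, and its zero set is the boundary.

Finally, resolve this pair by a procedure that commutes with smooth morphisms \cite{Wan}. The result is again locally a product over $T$.
\end{proof}

\end{document}
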